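\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\UMD}{\operatorname{UMD}}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pn}[1]{\left\llbracket #1\right\rrbracket}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The $T(1)$ Theorem under H\"ormander's Condition\\ on Spaces of Homogeneous Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

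\begin{abstract}
We prove the $T(1)$ theorem for singular integral operators whose kernels satisfy only H\"ormander's integral condition. The domain is an arbitrary space of homogeneous type, the functions take values in an arbitrary $\UMD$ space, and no size estimate is imposed on the kernel. An example shows that the theorem fails if the supremum in H\"ormander's condition is replaced by an average.
\end{abstract}

\section{Introduction}

David and Journ\'e \cite{DJ} showed that a singular integral operator $T$ on $\mathbb R^n$ with a H\"older continuous kernel is bounded on $L^2$ exactly when it is weakly bounded and $T1,T^*1\in\BMO$. Figiel \cite{Fi} found a martingale proof that applies to functions with values in a $\UMD$ space. M\"uller and Passenbrunner \cite{MP} carried his method to normal, atomless spaces of homogeneous type, for kernels whose Haar coefficients have power decay. Vector valued theorems for H\"older kernels and non-doubling measures are due to Hyt\"onen \cite{Hy} and Martikainen \cite{Ma}.

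Once $T$ is known to be bounded on $L^2$, its boundedness on scalar $L^p$ requires much less, namely H\"ormander's condition \cite{Ho}
\begin{equation}\label{eq:H}
\sup_{y\ne y'}\int_{d(x,y)\ge A\,d(y,y')}\big(|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\big)\,d\mu(x)\le C_0 .
\end{equation}
It is an old problem whether \eqref{eq:H} also suffices for the $T(1)$ theorem; see \cite{Ya}. Progress has mostly been measured by the exponent $\alpha$ in the condition $\int_0^1\omega(t)(1+\log\frac1t)^\alpha\frac{dt}t<\infty$ on the modulus of continuity $\omega$ of the kernel. The scalar theorem with $\alpha=1/2$ is implicit in \cite{Fi} and explicit in Deng, Yan and Yang \cite{DYY}. Grau de la Herr\'an and Hyt\"onen \cite{GH} extended it to non-doubling measures. For $\UMD$ valued functions one has a theorem with an exponent $\alpha\ge1/2$ determined by type and cotype (\cite{Fi}, \cite{AMV}). Very recently Li \cite{Li} reached $\alpha=0$, the Dini condition, for scalar functions on $\mathbb R^n$. His proof uses pointwise size and smoothness estimates and Plancherel's theorem.

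Here we prove the $T(1)$ theorem under \eqref{eq:H} alone, on every space of homogeneous type and for every $\UMD$ space (Theorem \ref{th:main}). To our knowledge this is new even for scalar functions on the real line. Two properties of Dini kernels are lost in passing to \eqref{eq:H}:
\begin{itemize}
\item A modulus of continuity tells in advance after how many further scales a given annular piece of the kernel is almost constant. Condition \eqref{eq:H} bounds only a sum over all pieces, and the supremum cannot be moved inside that sum.
\item For a Dini kernel, regularity in one variable improves both bounds in Schur's test. Under \eqref{eq:H} it improves only one of them.
\end{itemize}
We meet the first difficulty with a combinatorial theorem on stopping times (Theorem \ref{th:comb}), which is the core of the paper. For the second, we subtract two paraproducts from the product $\la f(y),g(x)\ra$ and cut the remainder into bounded pieces, each of which has cancellation in one variable. The stopping times for this cut come from a duality argument (Theorem \ref{th:gauge}), and only there is the $\UMD$ property used. Splitting the kernel into annuli and correcting by paraproducts are steps that we share with \cite{Fi,MP,Li}.

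\section{Martingale Preliminaries}

We gather here the probabilistic inequalities needed later. Throughout, $E$ is a $\UMD$ space, $1<p<\infty$ and $p'=p/(p-1)$. The letters $\eps_k$ denote independent random signs, and $\|\cdot\|_p$ integrates over all variables present. Constants in $\lesssim$ and $\approx$ may depend on $E$, $p$, the structural constants of $X$ and the number $A$ in \eqref{eq:H}.

\subsection{$\UMD$ Spaces}
By definition, $E$-valued martingale differences satisfy $\|\sum\eps_kd_k\|_p\approx\|\sum d_k\|_p$. We use Kahane's contraction principle and the following facts, for which we refer to \cite{HNVW}.
\begin{enumerate}
\item The dual $E^*$ is a $\UMD$ space, and $L^p_E$ has finite cotype.
\item (Stein's inequality, \cite{Bo}.) For every filtration, $\|\sum\eps_k\E(u_k|\mathcal G_k)\|_p\lesssim\|\sum\eps_ku_k\|_p$.
\item (Decoupling, \cite{Mc}.) Let $(\zeta_k)$ be adapted to $(\mathcal G_k)$. Let $(\zeta_k')$ be, conditionally on $\mathcal G_\infty$, independent with laws $\Prob(\zeta_k\in\cdot\,|\mathcal G_{k-1})$. Then $\|\sum\eps_k\zeta_k\|_p\approx\|\sum\eps_k\zeta_k'\|_p$.
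\end{enumerate}
For scalar martingales with $M_0=0$ we use Davis' inequality $\E\max|M_k|\lesssim\E(\sum|dM_k|^2)^{1/2}$ and Fefferman's inequality $|\E\, bM_n|\lesssim\|b\|_{\BMO}\,\E\max|M_k|$; see \cite{Ga}. For the dyadic filtrations below, $\|b\|_{\BMO}$ is comparable to the supremum of the mean oscillations of $b$ over the cubes.

\subsection{Poisson Sums}
Let $\nu$ be a finitely supported finite measure on $E$. Put $Y_\nu=\sum\eps_i\xi_i$, where the $\xi_i$ are the points of a Poisson process with intensity $\nu$. If $\nu$ is random, $Y_\nu$ is formed conditionally on $\nu$. We write $\pn\nu=\|Y_\nu\|_p$. The next lemma recasts decoupling and cotype in this notation.

\begin{lemma}\label{lem:poisson}
\begin{enumerate}
\item[(a)] $\pn\cdot$ is monotone and subadditive. There is $\kappa>0$ with $\pn{t\nu}\lesssim t^\kappa\pn\nu$ for $0<t\le1$.
\item[(b)] For random vectors $\xi_k$ we have $\pn{\sum\delta_{\xi_k}}\approx\|\sum\eps_k\xi_k\|_p$.
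\item[(c)] If the random measures $\nu_k$ have mass at most $2$ and are adapted to $(\mathcal G_k)$, then $\pn{\sum\nu_k}\approx\pn{\sum\E(\nu_k|\mathcal G_{k-1})}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$Y_{\nu+\nu'}$ is the sum of conditionally independent symmetric copies of $Y_\nu$ and $Y_{\nu'}$. This gives monotonicity and subadditivity. If $L^p_E$ has cotype $q$, it also gives $N^{1/q}\pn{\nu/N}\lesssim\pn\nu$. So (a) holds with $\kappa=1/q$.

Next let $\zeta_k$ be independent with laws $\nu_k$. We claim that
\begin{equation}\label{eq:pois}
\pn{\textstyle\sum\nu_k}\approx\big\|{\textstyle\sum}\eps_k\zeta_k\big\|_p .
\end{equation}
Realize the Poisson process of $\nu_k$ as $N_k$ independent copies of $\zeta_k$, where $N_k$ is Poisson with mean $1$. The Poisson sum is then $\sum_{i\ge1}Y_i$, with $Y_i$ distributed as $\sum_k\eps_k1_{\{N_k\ge i\}}\zeta_k$. By symmetry and Jensen's inequality its norm is at least $\|Y_1\|_p\ge(1-e^{-1})\|\sum\eps_k\zeta_k\|_p$. Conversely, $\Prob(N_k\ge i)\le1/i!$. Distributing the indices $k$ independently and uniformly among $i!$ classes and using cotype, we get $\|Y_i\|_p\lesssim(i!)^{-\kappa}\|\sum\eps_k\zeta_k\|_p$. This proves \eqref{eq:pois}, and (b) follows by conditioning.

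In (c) we may halve the measures and add mass at $0$ to make them probabilities. Sample $\zeta_k$ from $\nu_k$ with fresh independent randomness. Given $\mathcal G_\infty$, the $\zeta_k$ are independent with laws $\nu_k$. Given the past, $\zeta_k$ has law $\E(\nu_k|\mathcal G_{k-1})$. Now combine \eqref{eq:pois} with decoupling.
\end{proof}

\section{Extracting Stopping Times on Spaces of Homogeneous Type}

After recalling dyadic cubes, we introduce functions of intervals of levels, called gauges, and measure their size by an optimal stopping problem. Theorem \ref{th:comb} shows that this size controls the oscillation of every family of martingales that satisfies a condition of H\"ormander type.

\subsection{Definitions}
A \emph{space of homogeneous type} $(X,d,\mu)$ is a quasimetric space with a Borel measure for which balls are measurable and $0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$. By \cite{MS}, a power of $d$ is equivalent to a metric. Passing to that metric affects \eqref{eq:H} only through the value of $A$.

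\paragraph{Standing assumption.} We suppose that $d$ is a metric. The space need not be normal, it may have atoms, and $\mu(X)$ may be infinite.

\subsection{Dyadic Cubes}
We use Christ's cubes \cite{Ch} in the form given by Hyt\"onen and Kairema \cite[Theorems 2.2 and 4.1]{HK}.

\begin{theorem}\label{th:cubes}
There are constants $\delta\in(0,1)$, $c_1,c_2>0$ and finitely many dyadic systems with the following properties. Each system is a sequence of Borel partitions $\mathcal D_s$, $s\in\mathbb Z$, of $X$, where $\mathcal D_{s+1}$ refines $\mathcal D_s$. Each $Q\in\mathcal D_s$ satisfies $B(x_Q,c_1\delta^s)\subseteq Q\subseteq B(x_Q,c_2\delta^s)$ for some point $x_Q$. Each ball of radius $r$ lies in a cube of one of the systems whose level $s$ satisfies $\delta^s\approx r$.
\end{theorem}

We fix one system; the others appear only in Lemma \ref{lem:neigh}. A cube always carries its level. We write $Q_s(x)$ for the cube of level $s$ containing $x$, $f_Q$ for the mean of $f$ on $Q$, $f_s=\E_sf$ for the conditional expectation at level $s$, and $df_s=f_s-f_{s-1}$.

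The cubes have small boundaries: for some $\gamma>0$,
\begin{equation}\label{eq:bdry}
\mu\{x\in Q:d(x,X\setminus Q)\le t\delta^s\}\lesssim t^\gamma\mu(Q),\qquad Q\in\mathcal D_s .
\end{equation}
Indeed, let $L_k$ be the union of the cubes of level $k\ge s$ in $Q$ at distance at most $\delta^k$ from $X\setminus Q$. These sets decrease. For a fixed large $m$ and any cube $R\subseteq Q$ of level $k$, the cube $Q_{k+m}(x_R)$ misses $L_{k+m}$. Hence $\mu(L_{k+m})\le(1-c)\mu(L_k)$.

Fix a constant $A_1\ge1$, which will be taken large in terms of $A$. Two cubes of level $s$ are \emph{neighbours} if their distance is at most $A_1\delta^s$, and \emph{close} if their parents are neighbours. Neighbours are close. Each cube is close to boundedly many cubes, all of comparable measure. Let $N(Q)$ be the union of the neighbours of $Q$, including $Q$.

The following lemma is a bounded-distance version of the shift and rearrangement estimates in \cite{Fi,MP}. The use of several dyadic systems for such estimates follows Tapiola \cite{Ta}.

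\begin{lemma}\label{lem:neigh}
For finitely many pairs $(Q_i,Q_i')$ of close cubes and vectors $e_i\in E$,
\begin{equation}\label{eq:shift}
\Big\|\sum\eps_i1_{Q_i'}e_i\Big\|_p\approx\Big\|\sum\eps_i1_{Q_i}e_i\Big\|_p .
\end{equation}
If the pairs are distinct and $f\in L^p_E$, then
\begin{equation}\label{eq:diff}
\Big\|\sum\eps_i1_{Q_i}(f_{Q_i'}-f_{Q_i})\Big\|_p\lesssim\|f\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Choose a cube $R_i\supseteq Q_i\cup Q_i'$ of comparable scale in one of the systems, and treat the systems separately. The conditional expectation of $1_{Q_i}$ at the level of $R_i$ is comparable to $1_{R_i}\ge1_{Q_i'}$. Stein's inequality, contraction and symmetry give \eqref{eq:shift}.

Now suppose that to finitely many cubes $R$ of one system we attach mean zero functions $\psi_R$ supported in $R$, with $|\psi_R|\lesssim1/\mu(R)$ and $\Lip(\psi_R|_R)\lesssim\delta^{-s}/\mu(R)$, where $s$ is the level of $R$. In that system,
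\[
1_R\int\psi_Rf\,d\mu=\sum_{k\ge1}\E_s\big(\mu(R)\,d(\psi_R)_{s+k}\,df_{s+k}\big),\qquad\mu(R)|d(\psi_R)_{s+k}|\lesssim\delta^k1_R .
\]
For each $k$ apply Stein's inequality, contraction and the $\UMD$ property. We obtain $\|\sum_R\eps_R1_R\int\psi_Rf\|_p\lesssim\sum_k\delta^k\|f\|_p$.

For a cube $Q$ of level $s$, let $\phi_Q$ be the multiple of $(c_1\delta^s-d(\cdot,x_Q))_+$ with integral one. Then
\[
\frac{1_{Q_i'}}{\mu(Q_i')}-\frac{1_{Q_i}}{\mu(Q_i)}=\Big(\frac{1_{Q_i'}}{\mu(Q_i')}-\phi_{Q_i'}\Big)+(\phi_{Q_i'}-\phi_{Q_i})+\Big(\phi_{Q_i}-\frac{1_{Q_i}}{\mu(Q_i)}\Big).
\]
The three terms are functions $\psi_R$ for $R=Q_i',R_i,Q_i$, and each cube occurs boundedly often. Together with \eqref{eq:shift} this proves \eqref{eq:diff}.
\end{proof}

\subsection{Windows and Gauges}\label{sec:gauges}
Let $X_0$ be a finite union of cubes of level $0$, and normalize $\mu(X_0)=1$. Fix $n\ge1$. For $0\le s\le n$, let $\F_s$ be generated by the cubes of level $s$ in $X_0$. No constant below depends on $X_0$ or $n$.

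\begin{definition}
A \emph{window} is an interval of integers $W\subseteq[0,n]$. A \emph{gauge} $a$ assigns to each window an $\F_{\max W}$-measurable function $a(W)\ge0$ that increases with $W$; we put $a(\emptyset)=0$. An \emph{adapted family} is a random sequence of disjoint windows $G_1<G_2<\dots$ whose right endpoints are stopping times. The \emph{value} of $a$ is
\[
V(a)=\sup\E\sum_ka(G_k),
\]
where the supremum runs over all adapted families.
\end{definition}

By monotonicity it suffices to consider adapted families that partition $[0,n]$. Their members are called \emph{blocks}. To a gauge $a$ we associate three further gauges. The first looks one step ahead:
\[
a^+(W)(x)=\max\big\{a[s,(u+1)\wedge n](x'):[s,u]\subseteq W,\ x'\in Q_u(x)\big\}.
\]
For $l\in\mathbb Z$, let $N_l(W)$ be the largest number of disjoint subwindows of $W$ on which $a^+>2^l$. Put
\[
a^\sharp(W)=\sum_l2^lN_l(W)^{1/2},\qquad\tilde a(W)=\max\Big(\sum_ia^+(W_i)^2\Big)^{1/2},
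\]
with the maximum over families of disjoint subwindows $W_i$ of $W$. Then $\tilde a\le2a^\sharp$ and $a[s,u+1]\le\tilde a[s,u]$. Moreover $\tilde a^2$ is \emph{superadditive}: $\sum\tilde a(W_i)^2\le\tilde a(W)^2$ for disjoint $W_i\subseteq W$. The next lemma is an inequality of L\'epingle type \cite{Lep}.

\begin{lemma}\label{lem:lepingle}
$V(\tilde a)\le2V(a^\sharp)\lesssim V(a^+)\lesssim V(a)$.
\end{lemma}

\begin{proof}
Let $G=[\alpha,\beta]$ be a block, of fixed index, in an adapted partition. At the first $u\in G$ with $a^+[\alpha,u]>\lambda$, we have $a[\alpha,(u+1)\wedge n]>\lambda$ on a child of the current cube. So
\[
\Prob(a^+(G)>\lambda)\lesssim\Prob(a[\alpha,(\beta+1)\wedge n]>\lambda).
\]
The enlarged blocks of even index form an adapted family, and so do those of odd index. Integration in $\lambda$ gives $V(a^+)\lesssim V(a)$.

For the middle inequality we may ignore blocks with $a^+(G)=0$. Let $L$ be the largest integer with $2^L<a^+(G)$. Then
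\begin{equation}\label{eq:amgm}
a^\sharp(G)=\sum_{k\ge0}2^{L-k}N_{L-k}(G)^{1/2}\le\sum_{k\ge0}2^{-k/2}\big(2^L+2^{L-k}N_{L-k}(G)\big).
\end{equation}
For $0\le r\le k$ define an adapted refinement $\mathcal P_{k,r}$ of the partition as follows. For $u\in G$ with $a^+[\alpha,u]>0$, let $l(u)$ be the largest integer congruent to $r$ modulo $k+1$ with $2^{l(u)}<a^+[\alpha,u]$. End the current piece at $u$ if its $a^+$-value exceeds $2^{l(u)}$, or if $u=\beta$.

Suppose that $l=L-k$ is congruent to $r$. Then $l(u)=l$ as soon as $a^+[\alpha,u]>2^l$. Hence every subwindow of $G$ with $a^+>2^l$ contains the right endpoint of a piece. Take $N_l(G)$ disjoint such subwindows. Each of them except possibly the first contains the right endpoint of a piece with $a^+>2^l$. Thus
\[
2^{L-k}N_{L-k}(G)\le a^+(G)+\sum_{r=0}^k\ \sum_{W\in\mathcal P_{k,r},\,W\subseteq G}a^+(W).
\]
By \eqref{eq:amgm}, $V(a^\sharp)\le\sum_k(k+3)2^{-k/2}\,V(a^+)$.
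\end{proof}

\subsection{The Combinatorial Theorem}
In the application of the following theorem, $z^s(x)$ will be the $s$-th annular piece of $K(x,\cdot)$, and \eqref{eq:hyp} will be H\"ormander's condition.

\begin{theorem}\label{th:comb}
Let $z^0,\dots,z^n$ be $\F_n$-measurable functions with values in a finite dimensional normed space $Z$. Put $z^s_t=\E_tz^s$ and assume that, at every point,
\begin{equation}\label{eq:hyp}
\sum_{s\le t}\|z^s-z^s_t\|\le1,\qquad0\le t\le n .
\end{equation}
Let $b$ be a gauge with $b^2$ superadditive. Let $\sigma_l(s)$ be the first $u\ge s$ with $b[s,u]>2^l$, or $n$ if there is none. Then there are $\F_{\sigma_l(s)}$-measurable functions $w^s_l$ such that, with an absolute constant $C$,
\[
\sum_{l\in\mathbb Z}2^l\sum_{s=0}^n\E\|z^s-w^s_l\|\le C\,V(b).
\]
\end{theorem}

The proof has four steps. We attach a depth and a centre to each window (Step 1), cut $[0,n]$ into blocks according to $b$ (Step 2), bound the errors by increments of depth (Step 3), and count these increments (Step 4). Up to the last paragraph, all estimates are pointwise.

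\begin{proof}
\textbf{Step 1: Depth.} The \emph{depth} of a window is
\[
h(W)=\min_{c\in Z^W}\ \max_{t\in W}\sum_{s\in W,\,s\le t}\|c^s-z^s_t\| .
\]
This is a gauge. It vanishes on singletons, and $h\le1$ by \eqref{eq:hyp}. Fix an $\F_{\max W}$-measurable minimizer $c(W)$. Taking $t=\max W$ and using \eqref{eq:hyp}, we get
\begin{equation}\label{eq:crude}
\sum_{s\in W}\|c(W)^s-z^s\|\le2 .
\end{equation}
Let $S\subseteq W\cap W'$, and let $U\subseteq W\cap W'$ be a possibly empty window lying strictly to the right of $S$. Then
\begin{equation}\label{eq:stable}
\sum_{s\in S}\|c(W)^s-c(W')^s\|\le h(W)+h(W')-2h(U).
\end{equation}
To see this, put $m=(c(W)+c(W'))/2$. By the definition of $h(U)$, there is $t\in U$ with $\sum_{s\in U,\,s\le t}\|m^s-z_t^s\|\ge h(U)$. Add the inequalities satisfied by $c(W)$ and $c(W')$ at this $t$. The indices in $U$ contribute at least $2h(U)$, and those in $S$ at least the left side of \eqref{eq:stable}. If $U$ is empty, take $t=\max S$.

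\medskip\noindent\textbf{Step 2: Blocks.} For each $l$, partition $[0,n]$ from left to right into \emph{$l$-blocks} $[\alpha,\sigma_l(\alpha)]$. Every $l$-block but the last has $b>2^l$, and every window with $b>2^l$ contains the right endpoint of an $l$-block. For an $l$-block $J$, let $J^+$ be the next one, let $J^*$ be the union of $J$ and the next two, and let $\widehat J$ be the union of the $l$-blocks at most $15$ places from $J$. Blocks that do not exist are omitted.

An $l$-block $J$ meets at most two $(l+1)$-blocks, since otherwise the middle one would lie in $J\setminus\{\max J\}$. If $J'$ is an $(l+1)$-block, then $b(J'\setminus\{\max J'\})\le2^{l+1}$. By superadditivity this window contains at most three $l$-blocks, so $J'$ meets at most five. If $J$ meets $J'$, it follows that
\begin{equation}\label{eq:incl}
J^+\subseteq J^*\cap J'^*,\qquad J^*\cup J'^*\subseteq\widehat J .
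\end{equation}
For the first inclusion, note that either $n\in J'^*$, or each of the two blocks after $J'$ contains the right endpoint of an $l$-block.

\medskip\noindent\textbf{Step 3: Approximation.} Let $J=[\alpha,v]$ be an $l$-block. Since $\sigma_l$ is nondecreasing, each $s\in J$ satisfies $v\le\sigma_l(s)\le\max(J\cup J^+)$. Let $s^*$ be the first $s\in J$ with
\[
h((v,\sigma_l(s)])\ge h((s,v]).
\]
It exists, because $s=v$ qualifies. For $s\in J$ define
\[
w^s_l=\begin{cases}c(J)^s,&s<s^*,\\ c([\alpha,\sigma_l(s^*)])^s,&s\ge s^*,\end{cases}\qquad\qquad c^s_l=c(J^*)^s .
\]
At time $\sigma_l(s)$ we know $J$, we know whether $s^*\le s$, and in that case we know $s^*$. So $w^s_l$ is $\F_{\sigma_l(s)}$-measurable.

Call $J$ \emph{inner} if it is not one of the last two $l$-blocks. For inner $J$ put
\[
\lambda_J=\min\Big\{h(J^+),\ \min_{s\in J}\max\big(h((s,v]),h((v,\sigma_l(s)])\big)\Big\}.
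\]
Since $[s,\sigma_l(s)]=\{s\}\cup(s,v]\cup(v,\sigma_l(s)]$, we have:
\begin{equation}\label{eq:witness}
\text{$\widehat J$ contains a window $W_J$ with $b(W_J)>2^l$ that is a union of three windows of depth $\le\lambda_J$.}
\end{equation}
We apply \eqref{eq:stable} with $W'=J^*$ and the following choices:
\[
\begin{array}{lll}
S=[\alpha,s^*), & W=J, & U=[s^*,v];\\
S=[s^*,v], & W=[\alpha,\sigma_l(s^*)],\quad & U=(v,\sigma_l(s^*)];\\
S=J\cap J',\quad & W=J'^*, & U=J^+ .
\end{array}
\]
The first row is needed only if $s^*>\alpha$. In the third, $J'$ runs over the at most two $(l+1)$-blocks meeting $J$. In each row $h(U)\ge\lambda_J$. In the first this holds because $s^*-1$ fails the test defining $s^*$, and in the second because $s^*$ passes it. With \eqref{eq:incl} we conclude that
\begin{equation}\label{eq:blockerr}
\sum_{s\in J}\big(\|w^s_l-c^s_l\|+\|c^s_l-c^s_{l+1}\|\big)\le8\big(h(\widehat J)-\lambda_J\big).
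\end{equation}
If $J$ is not inner, the same choices with $U=\emptyset$ bound the left side by $8$.

On the event $b[0,n]\le2^l$ we have $\sigma_l(s)=n$ for all $s$, and there we redefine $w^s_l=z^s$. So we may assume $b[0,n]>0$, and only $l\le L$ matters, where $L$ is the largest integer with $2^L<b[0,n]$. There are at most four $L$-blocks, so $\sum_s\|c^s_L-z^s\|\le8$ by \eqref{eq:crude}. Telescoping $c^s_l-c^s_L$ and summing the geometric weights, we obtain from \eqref{eq:blockerr}
\begin{equation}\label{eq:total}
\sum_l2^l\sum_s\|z^s-w^s_l\|\le C\,b[0,n]+C\int_0^1\sum_l2^l\,\#\big\{J\text{ inner $l$-block}:\lambda_J<\lambda<h(\widehat J)\big\}\,d\lambda .
\end{equation}

\medskip\noindent\textbf{Step 4: Counting.} Fix $\lambda$. Form the adapted partition $\mathcal P_\lambda$ in which each block ends as soon as its depth exceeds $\lambda$, or at $n$. For $G\in\mathcal P_\lambda$, let $\overline G$ be the union of the blocks at most six places from $G$. A window of depth at most $\lambda$ meets at most two blocks. A window of larger depth contains the right endpoint of a block.

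Let $J$ be counted in \eqref{eq:total}. By \eqref{eq:witness}, $W_J$ meets at most six blocks of $\mathcal P_\lambda$, while $\widehat J$ contains some point $\max G$. Choose such a point nearest to $W_J$. Then $G$ or its successor meets $W_J$. Hence $W_J\subseteq\overline G$ and $2^l<b(\overline G)$. For given $G$ and $l$, at most $31$ blocks $J$ satisfy $\max G\in\widehat J$. So the integrand in \eqref{eq:total} is at most $62\sum_{G\in\mathcal P_\lambda}b(\overline G)$.

The windows $\overline G$ split into $13$ adapted families. Thus the integrand has expectation at most $62\cdot13\,V(b)$ for each $\lambda$. Since also $\E\,b[0,n]\le V(b)$, the theorem follows.
\end{proof}

\section{Decomposing Singular Integral Operators}

We now state the $T(1)$ theorem, reduce it to a dyadic statement, and prove the latter by means of Theorem \ref{th:comb}.

\subsection{Integral Operators}
Let $\Lip_b$ denote the Lipschitz functions on $X$ with bounded support. (H\"older test functions are covered by replacing $d$ with a power of $d$.) A \emph{bump} on a ball $B$ of radius $r$ is a function vanishing outside $B$ with $|\phi|\le1$ and $\Lip\phi\le1/r$.

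\begin{definition}
A \emph{H\"ormander operator} $T$ is a bilinear form $\la Tf,g\ra$ on $\Lip_b\times\Lip_b$ such that
\[
\la Tf,g\ra=\iint K(x,y)f(y)g(x)\,d\mu(y)\,d\mu(x)
\]
whenever the supports of $f$ and $g$ have positive distance. Here $K$ is integrable on products of bounded sets at positive distance, and satisfies \eqref{eq:H} for some $A\ge2$.
\end{definition}

Let $\psi\in\Lip_b$ have mean zero and vanish outside $B$, and let $u$ vanish on $(2A+1)B$. By \eqref{eq:H},
\begin{equation}\label{eq:far}
|\la Tu,\psi\ra|+|\la T\psi,u\ra|\le C_0\|\psi\|_1\|u\|_\infty .
\end{equation}
After splitting $u$ by a cutoff, the kernel therefore defines both pairings for every bounded Lipschitz function $u$, and \eqref{eq:far} persists. The weak boundedness property and the condition $T1,T^*1\in\BMO$ read
\begin{align}
|\la T\phi,\phi'\ra|&\le C_0\mu(B)&&\text{for all bumps $\phi,\phi'$ on a ball $B$},\label{eq:WBP}\\
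|\la T1,\psi\ra|+|\la T\psi,1\ra|&\le C_0\mu(B)\|\psi\|_\infty&&\text{for all $B$ and $\psi$ as above}.\label{eq:BMO}
\end{align}

\subsection{Statement of the Main Theorems}

\begin{theorem}\label{th:main}
Let $T$ be a H\"ormander operator on a space of homogeneous type that satisfies \eqref{eq:WBP} and \eqref{eq:BMO}. For every $\UMD$ space $E$ and $1<p<\infty$, $T$ extends to a bounded operator on $L^p_E(X)$, and
\[
\|T:L^p_E(X)\to L^p_E(X)\|\le C\,C_0,
\]
where $C$ depends only on $E$, $p$, $A$ and the structural constants of $X$.
\end{theorem}

\begin{remark}
By the Cauchy--Schwarz inequality and \eqref{eq:far}, an $L^2$-bounded H\"ormander operator satisfies \eqref{eq:WBP} and \eqref{eq:BMO}. So these conditions characterize boundedness, and \emph{every $L^2$-bounded H\"ormander operator is bounded on all the spaces $L^p_E(X)$}. On $\mathbb R^n$ one may use $C_c^\infty$ and smooth bumps instead: it suffices to take smooth cutoffs and partitions of unity in the proof.
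\end{remark}

We derive Theorem \ref{th:main} from its dyadic counterpart.

\begin{theorem}\label{th:dyadic}
Let $K$ be constant on products of cubes of level $n$, and let $T$ be the integral operator with kernel $K$. Assume that for all cubes $Q$ of level at most $n$:
\begin{enumerate}
\item[(D1)] $\int_{X\setminus N(Q)}(|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|)\,d\mu(x)\le1$ for $y,y'\in Q$;
\item[(D2)] $|\la T1_{Q'},1_Q\ra|\le\mu(Q)$ if $Q'$ is close to $Q$;
\item[(D3)] $|\la T1_{N(Q)},\psi\ra|+|\la T\psi,1_{N(Q)}\ra|\le\mu(Q)\|\psi\|_\infty$ if $\psi=\E_n\psi$ has mean zero and vanishes outside $Q$.
\end{enumerate}
Then $|\la Tf,g\ra|\lesssim\|f\|_{L^p_E}\|g\|_{L^{p'}_{E^*}}$ for boundedly supported $f,g$, with a constant independent of $n$.
\end{theorem}

\begin{remark}
The truncated Haar expansions of the admissible kernels of \cite{MP} satisfy (D1) and (D2) up to a constant, by summation of geometric series, and (D3) then follows from the $\BMO$ hypothesis. So Theorem \ref{th:dyadic} contains the $T(1)$ theorem of \cite{MP}.
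\end{remark}

The vector valued part of the argument is isolated in the next theorem, which does not involve the kernel. In the setting of Section \ref{sec:gauges}, let $f:X_0\to E$ and $g:X_0\to E^*$ be $\F_n$-measurable with $\|f\|_p=\|g\|_{p'}=1$. Put
\begin{equation}\label{eq:defH}
\Pi_u=\sum_{t=1}^u\la f_{t-1},dg_t\ra,\quad\Pi_v'=\sum_{t=1}^v\la df_t,g_{t-1}\ra,\quad H_{u,v}(x,y)=\la f_v(y),g_u(x)\ra-\Pi_u(x)-\Pi'_v(y).
\end{equation}
Then $H_{u,v}$ is a martingale in $(u,x)$ and in $(v,y)$ separately.

\begin{theorem}\label{th:gauge}
We have $\E\max_u(|\Pi_u|+|\Pi_u'|)\lesssim1$. Moreover, there is a gauge $a$, vanishing on singletons, such that $V(a)\lesssim1$ and
\begin{equation}\label{eq:gauge}
|H_{u,v}(x,y)-H_{s,s}(x,y)|\le a[s,u](x)+a[s,v](y)
\end{equation}
whenever $u,v\ge s$ and $Q_s(x)$ is close to $Q_s(y)$.
\end{theorem}

The first assertion is Bourgain's paraproduct estimate (see \cite{Fi}); it will come out of the proof of the second. Finally, we show that the supremum in \eqref{eq:H} cannot be relaxed to an average. Averaged conditions of this kind were studied, for operators already bounded on $L^2$, by Suzuki \cite{Su}.

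\begin{proposition}\label{prop:example}
Let $X=\{-1,1\}^{\mathbb N}$ with the uniform product measure and $d(x,y)=2^{-t}$, where $t$ is the number of common initial coordinates. There are bounded symmetric kernels $K$ with arbitrarily large $\|T\|_{L^2\to L^2}$ such that $T1=0$, $|K|\le2/d$, \eqref{eq:WBP} holds with $C_0=3$, and for every ball $Q$
\[
\frac1{\mu(Q)^2}\int_Q\int_Q\int_{X\setminus Q}|K(x,y)-K(x,y')|\,d\mu(x)\,d\mu(y)\,d\mu(y')\le32 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $C_0=1$. For each $k$, take a maximal $\delta^k$-separated set $\{x_i\}$. Normalizing the functions $(2-\delta^{-k}d(\cdot,x_i))_+$ by their sum gives a partition of unity $\{\phi_i\}$. Put
\[
S_ku=\sum_i\phi_i\,m_i(u),\qquad m_i(u)=\int u\phi_i\,d\mu\Big/\int\phi_i\,d\mu .
\]
The operator $S_k$ preserves constants and integrals, and enlarges supports by at most $4\delta^k$. Also $\|S_ku\|_\infty\le\|u\|_\infty$ and $\Lip S_ku\lesssim\delta^{-k}\|u\|_\infty$. In the sum
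\begin{equation}\label{eq:IS}
(I-S_k)u=\sum_i\phi_i\,(u-m_i(u))
\end{equation}
each term has mean zero, and vanishes if $u$ is constant on $B(x_i,2\delta^k)$.

By a \emph{$k$-atom} we mean a bounded multiple of a mean zero bump on a ball $B$ of radius $\approx\delta^k$. Splitting $u$ by a cutoff and using \eqref{eq:WBP} and \eqref{eq:far}, we find that a $k$-atom $\psi$ satisfies
\begin{equation}\label{eq:atom}
|\la T\psi,u\ra|+|\la Tu,\psi\ra|\lesssim\mu(B)\big(\|u\|_\infty+\delta^k\Lip u\big).
\end{equation}

Define $\la T_nf,g\ra=\la TS_n\E_nf,S_n\E_ng\ra$. The kernel of $T_n$ is constant on products of cubes of level $n$. We check (D1)--(D3) up to a constant. For cubes $I,I'\subseteq Q$ of level $n$, apply \eqref{eq:far} to $\psi=S_n(1_I/\mu(I)-1_{I'}/\mu(I'))$ and $S_nu$, where $u=\E_nu$ has bounded support, $|u|\le1$ and $u=0$ on $N(Q)$. This is allowed if $A_1$ is large, and the supremum over $u$ gives (D1). Similarly, (D3) follows from \eqref{eq:BMO} for $S_n\psi$ and \eqref{eq:far} for $u=1-S_n1_{N(Q)}$.

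For (D2), let $Q,Q'$ be close cubes of level $s$ and put $\tau_k=\la TS_k1_{Q'},S_k1_Q\ra$. By \eqref{eq:WBP}, $|\tau_s|\lesssim\mu(Q)$. For $k\ge s$ we use \eqref{eq:IS} in the identity
\[
(S_{k+1}-S_k)1_Q=S_{k+1}(I-S_k)1_Q-(I-S_{k+1})S_k1_Q .
\]
It exhibits the left side as a sum of $k$-atoms on boundedly overlapping balls, each of which meets both $Q$ and $X\setminus Q$. Such a ball has measure comparable to that of a cube of level $k$ in $Q$ which it meets. By \eqref{eq:bdry} the balls have total measure $\lesssim\delta^{\gamma(k-s)}\mu(Q)$. The same holds for $Q'$. So \eqref{eq:atom} gives $|\tau_{k+1}-\tau_k|\lesssim\delta^{\gamma(k-s)}\mu(Q)$, and $|\tau_n|\lesssim\mu(Q)$.

By Theorem \ref{th:dyadic}, the operators $T_n$ are uniformly bounded on $L^p_E$. For fixed $f\in\Lip_b$,
\[
f-S_n\E_nf=(I-S_n)f+\sum_{R\in\mathcal D_n}S_n\big(1_R(f-f_R)\big)
\]
is $\delta^n\Lip f$ times a sum of $n$-atoms, whose balls have bounded total measure as $n\to\infty$. By \eqref{eq:atom}, $\la T_nf,g\ra\to\la Tf,g\ra$ for $f,g\in\Lip_b$. Hence $|\la Tf,g\ra|\lesssim\|f\|_p\|g\|_{p'}$ for $f\in\Lip_b\otimes E$ and $g\in\Lip_b\otimes E^*$. These subspaces are dense, and the theorem follows.
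\end{proof}

It remains to prove Theorems \ref{th:dyadic} and \ref{th:gauge} and Proposition \ref{prop:example}.

\subsection{The Proof of Theorem \ref{th:dyadic}}
We take Theorem \ref{th:gauge} for granted. We may assume $f=f_n$ and $g=g_n$. Choose a level smaller than $n$ at which all cubes meeting the supports of $f$ or $g$ are neighbours of each other, and renumber it as level $0$. Let $X_0$ be the union of the sets $N(Q)$ for these cubes $Q$. Rescale $\mu$ and $K$ inversely so that $\mu(X_0)=1$, and normalize $f$ and $g$.

On $X_0\times X_0$, let $\chi_s(x,y)$ indicate that $Q_s(x)$ and $Q_s(y)$ are neighbours. These functions decrease in $s$. Put $K_s=K(\chi_{s-1}-\chi_s)$, and write $\la\cdot,\cdot\ra$ also for integration over $X_0\times X_0$. By \eqref{eq:defH} and summation by parts,
\begin{equation}\label{eq:decomp}
\begin{split}
\la Tf,g\ra={}&\la K\chi_0,\Pi_n(x)+\Pi_n'(y)\ra+\la K\chi_0,H_{0,0}\ra\\
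&+\sum_{s=1}^n\la K\chi_{s-1},H_{s,s}-H_{s-1,s-1}\ra+\sum_{s=1}^n\la K_s,H_{n,n}-H_{s,s}\ra .
\end{split}
\end{equation}

The function $\Pi_n$ lives on the cubes $Q$ of level $0$ that meet the support of $f$. On such a cube $\int K\chi_0\,d\mu(y)=T1_{N(Q)}$. By (D1) and (D3), this function has bounded mean oscillation on all subcubes of $Q$. The same applies to $\Pi_n'$ and the transpose. So the first term of \eqref{eq:decomp} is $\lesssim1$ by Fefferman's inequality. The second is $\lesssim1$ by (D2) and H\"older's inequality. By (D2) and \eqref{eq:gauge}, the third is $\lesssim\sum_s\E\,a[s-1,s]\le2V(a)$.

For the fourth term, let $Z$ be the space of $\F_n$-measurable scalar functions with the $L^1$ norm. Put $z^0=0$ and $z^s(x)=K_s(x,\cdot)$. If $x,x'$ lie in a cube $Q$ of level $t$, then $\chi_s(x,\cdot)=\chi_s(x',\cdot)$ for $s\le t$. Hence
\[
\sum_{s\le t}\|z^s(x)-z^s(x')\|\le\int_{X\setminus N(Q)}|K(x,y)-K(x',y)|\,d\mu(y)\le1 .
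\]
Averaging in $x'$ gives \eqref{eq:hyp}. Let $\sigma_l(s)$ and $w^s_l$ be given by Theorem \ref{th:comb} with $b=\tilde a$. Note that $a[s,\sigma_l(s)]\le2^l$, since either $\sigma_l(s)=s$ or $a[s,\sigma_l(s)]\le\tilde a[s,\sigma_l(s)-1]\le2^l$.

Fix $s$ and put
\[
H^{l,m}(x,y)=(\chi_{s-1}-\chi_s)(x,y)\,\big(H_{\sigma_l(s)(x),\,\sigma_m(s)(y)}-H_{s,s}\big)(x,y).
\]
By \eqref{eq:gauge}, $|H^{l,m}|\le2^l+2^m$. Since $\sigma_l(s)=n$ for large $l$,
\[
\la K_s,H_{n,n}-H_{s,s}\ra=\sum_l\la K_s,H^{l+1,l+1}-H^{l,l+1}\ra+\sum_l\la K_s,H^{l,l+1}-H^{l,l}\ra .
\]
For fixed $y$, optional stopping shows that $H^{l+1,l+1}-H^{l,l+1}$ has conditional expectation zero with respect to $\F_{\sigma_l(s)}$ in the variable $x$. We may therefore subtract $w^s_l(x)$ from $K_s(x,\cdot)$, and get
\[
|\la K_s,H^{l+1,l+1}-H^{l,l+1}\ra|\le2^{l+3}\,\E\|z^s-w^s_l\| .
\]
By Theorem \ref{th:comb} and Lemma \ref{lem:lepingle}, the sum over $s$ and $l$ is $\lesssim V(\tilde a)\lesssim V(a)\lesssim1$. The terms $H^{l,l+1}-H^{l,l}$ have cancellation in $y$, and the same argument applies with $z^s(y)=K_s(\cdot,y)$. \qed

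\subsection{Selected Martingale Increments}
A \emph{selection} consists of an adapted family and, for each of its windows $G$, an $\F_{\max G}$-measurable subwindow $[s_G,u_G]\subseteq G$. The times $s_G,u_G$ need not be stopping times. By extending the windows to the left and adding a last one if necessary, we may assume that the family is a partition. We write $G(s)$ for the block containing $s$, and $\xi_G=f_{u_G}-f_{s_G}$.

\begin{lemma}\label{lem:select}
Every selection satisfies $\|\sum_G\eps_G\xi_G\|_p\lesssim\|f\|_p$.
\end{lemma}

\begin{proof}
It suffices to treat $f_{j_G}-f_{\min G}$ for an $\F_{\max G}$-measurable point $j_G\in G$. We use a random version of the familiar passage from Carleson sequences to sparse families. Put $\omega_s=\Prob(j_{G(s)}=s|\F_s)$. With independent uniform variables $U_s$ on $[0,1]$, \emph{mark} the time $s$ if $U_s\le\omega_s/2$. Let $m_G$ be the last mark in $G$, or $\min G$ if there is none.

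Given $\F_s$ and $U_s$, the expected number of marks in $G(s)$ after $s$ is $\frac12\Prob(j_{G(s)}>s|\F_s)\le\frac12$. So, given $\F_s$, the time $s$ is the last mark of its block with probability at least $\omega_s/4$. For a block $G=[\alpha,\beta]$ of fixed index it follows that
\[
\E\big(\delta_{f_{j_G}-f_\alpha}\big|\F_\alpha\big)=\E\Big(\sum_{s\in G}\omega_s\delta_{f_s-f_\alpha}\Big|\F_\alpha\Big)\le4\,\E\big(\delta_{f_{m_G}-f_\alpha}\big|\F_\alpha\big).
\]
Apply Lemma \ref{lem:poisson} along the successive $\sigma$-algebras $\F_\alpha$, enlarged by the $U_s$ with $s<\alpha$. It gives
\[
\Big\|\sum\eps_G(f_{j_G}-f_\alpha)\Big\|_p\lesssim\Big\|\sum\eps_G(f_{m_G}-f_\alpha)\Big\|_p\le\Big\|\sum\eps_G(f_\beta-f_\alpha)\Big\|_p+\Big\|\sum\eps_G(f_\beta-f_{m_G})\Big\|_p .
\]
For fixed $(U_s)$, the marks and the endpoints of the blocks form an increasing sequence of stopping times. The vectors $f_\beta-f_{m_G}$ are among the increments of $f$ along this sequence. Likewise the $f_\beta-f_\alpha$ are among the increments along the endpoints alone. Contraction and the $\UMD$ property finish the proof.
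\end{proof}

There are finitely many selections $\theta$. To each of them we associate the random measures
\[
\nu^\theta_s=\E\big(1_{\{s_{G(s)}=s\}}\,\delta_{\xi_{G(s)}}\big|\F_s\big).
\]
The duality argument will produce convex combinations of these. Since $\pn\cdot$ is not convex, they require a separate estimate.

\begin{lemma}\label{lem:mixture}
If $p_\theta\ge0$ and $\sum p_\theta=1$, then $\pn{\sum_\theta p_\theta\sum_s\nu^\theta_s}\lesssim\|f\|_p$.
\end{lemma}

\begin{proof}
First fix $\theta$. Let $\omega_s$ be the mass of $\nu^\theta_s$, and let $R_s=\sum_{t\in G(s),\,t>s}\omega_t$. We have $\E(\omega_s+R_s|\F_s)\le1$. Expanding the power and conditioning repeatedly gives $\E(R_s^k|\F_s)\le k!$, so $\Prob(R_s\ge j|\F_s)\le2e^{-j/2}$. For a block $G$ and $j\ge0$ put
\[
\nu_{G,j}=\sum_{s\in G}1_{\{j\le R_s<j+1\}}\nu^\theta_s .
\]
This measure is $\F_{\max G}$-measurable and has mass at most $2$. Moreover
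\begin{equation}\label{eq:decay}
\E(\nu_{G,j}|\F_{\min G})\le2e^{-j/2}\,\E(\delta_{\xi_G}|\F_{\min G}).
\end{equation}

Now list the blocks of all selections, each labelled by its $\theta$, in the order of their left endpoints. Break ties by a fixed order of the $\theta$, and write $p_G=p_\theta$. For each pair $(\theta,t)$ toss an independent coin that shows heads with probability $p_\theta/2$. Attach it to the block of $\theta$ starting at $t$, if there is one. Call $G$ \emph{free} if no earlier block of the list that contains $\min G$ shows heads. Call $G$ \emph{chosen} if it is free and shows heads.

Each selection has one block containing $\min G$. So, at every point of $X_0$, the block $G$ is free with probability at least $1/2$. The chosen blocks are disjoint. For fixed coins, it is known at time $\min G$ whether $G$ is chosen, so the chosen blocks form a selection. For each $j$ we now have
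\begin{align*}
\pn{\sum_Gp_G\nu_{G,j}}&\lesssim\pn{\sum_{G\text{ free}}\frac{p_G}2\nu_{G,j}}\lesssim\pn{\sum_{G\text{ chosen}}\nu_{G,j}}\lesssim\pn{\sum_{G\text{ chosen}}\E(\nu_{G,j}|\F_{\min G})}\\
&\lesssim e^{-\kappa j/2}\Big\|\sum_{G\text{ chosen}}\eps_G\xi_G\Big\|_p\lesssim e^{-\kappa j/2}\|f\|_p .
\end{align*}
For the first inequality, fix the point of $X_0$ and write the Poisson sum as a sum of independent symmetric terms indexed by $G$. Jensen's inequality in the coins, contraction and subadditivity then apply. The second is Lemma \ref{lem:poisson}(c) for a fixed point, along the list of coins. The third is the same statement for fixed coins, along the left endpoints of the chosen blocks. The fourth combines \eqref{eq:decay} with all three parts of Lemma \ref{lem:poisson}, and the last is Lemma \ref{lem:select}. Summing over $j$ completes the proof.
\end{proof}

\subsection{The Proof of Theorem \ref{th:gauge}}
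Put $\Lambda(s,u)=\sum_{s<t\le u}\la f_{t-1}-f_s,dg_t\ra$ and $\Lambda'(s,v)=\sum_{s<t\le v}\la df_t,g_{t-1}-g_s\ra$. With $\xi=f_v(y)-f_s(y)$ and $\eta=g_u(x)-g_s(x)$ we have
\begin{equation}\label{eq:Hsplit}
(H_{u,v}-H_{s,s})(x,y)=\la\xi,\eta\ra+\big[\la f_s(y)-f_s(x),\eta\ra+\la\xi,g_s(x)-g_s(y)\ra\big]-\big[\Lambda(s,u)(x)+\Lambda'(s,v)(y)\big].
\end{equation}
We construct gauges $a_1,a_2,a_3$ for the three terms. Each vanishes on singletons and has value $\lesssim1$, so $a=a_1+a_2+a_3$ is the required gauge.

\medskip\noindent\textbf{Step 1: The product of increments.} Consider pairs $e=(Q,I)$ of cubes $I\subseteq Q\subseteq X_0$ with levels $0\le s<u\le n$. A nonnegative function $\phi$ on such pairs defines a gauge
\[
\bar\phi(W)(x)=\max\{\phi(Q_s(x),Q_u(x)):s,u\in W,\ s<u\},
\]
where $\max\emptyset=0$. Let $m_\theta(e)$ be the measure of the set of points of $I$ at which the selection $\theta$ picks $[s,u]$. Then $V(\bar\phi)=\max_\theta\sum_em_\theta(e)\phi(e)$.

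For $e=(Q,I)$ and $e'=(Q',I')$ with $Q,Q'$ close, put $c(e,e')=|\la f_{I'}-f_{Q'},g_I-g_Q\ra|$. Finite dimensional linear programming duality gives
\begin{equation}\label{eq:LP}
\min\big\{V(\bar\phi)+V(\bar\psi):\phi,\psi\ge0,\ \phi(e)+\psi(e')\ge c(e,e')\big\}=\max_\pi\sum\pi(e,e')c(e,e').
\end{equation}
Here $\pi\ge0$ lives on these pairs $(e,e')$, and each of its two marginals is dominated by a convex combination of the $m_\theta$.

Given $\pi$, let $(e_i,e_i')$ be the points of a Poisson process with intensity $\pi(e,e')/\mu(Q)$. Put $\xi_i=f_{I_i'}-f_{Q_i'}$ and $\eta_i=g_{I_i}-g_{Q_i}$. By randomization, H\"older's inequality, contraction and \eqref{eq:shift},
\[
\sum\pi c=\E\int\sum_i1_{Q_i}|\la\xi_i,\eta_i\ra|\,d\mu\lesssim\Big\|\sum\eps_i1_{Q_i'}\xi_i\Big\|_p\,\Big\|\sum\eps_i1_{Q_i}\eta_i\Big\|_{p'} .
\]
Suppose that the second marginal of $\pi$ is at most $\sum p_\theta m_\theta$. For fixed $y$, the $\xi_i$ with $y\in Q_i'$ form a Poisson process. Since $\mu(Q)\approx\mu(Q')$, its intensity is at most a constant times
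\[
\sum_\theta p_\theta\sum_{Q'\ni y}\sum_{I'}\frac{m_\theta(Q',I')}{\mu(Q')}\,\delta_{f_{I'}-f_{Q'}}\le\sum_\theta p_\theta\sum_s\nu^\theta_s(y).
\]
So the first factor is $\lesssim1$ by Lemma \ref{lem:mixture}. The same lemma for $E^*$ and $p'$ bounds the second. We take $a_1=\bar\phi+\bar\psi$ for a minimizing pair in \eqref{eq:LP}.

\medskip\noindent\textbf{Step 2: Differences between close cubes.} Let $a_2(W)(x)$ be the maximum of
\[
|\la f_{Q'}-f_s(x),g_u(x)-g_s(x)\ra|+|\la f_u(x)-f_s(x),g_{Q'}-g_s(x)\ra|
\]
over $[s,u]\subseteq W$ and $Q'$ close to $Q_s(x)$. In each block $G$ of an adapted partition choose maximizers $s_G,u_G,Q_G'$. The first summands contribute at most a constant times
\[
\Big\|\sum_G\eps_G(f_{Q_G'}-f_{s_G})\Big\|_p\,\Big\|\sum_G\eps_G(g_{u_G}-g_{s_G})\Big\|_{p'} .
\]
At each point the levels $s_G$ are distinct. So the first factor is $\lesssim1$ by contraction and \eqref{eq:diff}. The second is $\lesssim1$ by Lemma \ref{lem:select}. The other summands are symmetric, and $V(a_2)\lesssim1$.

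\medskip\noindent\textbf{Step 3: Iterated sums.} Let $a_3(W)=\max_{[s,u]\subseteq W}(|\Lambda(s,u)|+|\Lambda'(s,u)|)$. We bound $V(a_3)$ by $V(a_1)$, using an argument in the spirit of L\^e's stochastic sewing lemma \cite{Le}. By symmetry we only treat $\Lambda$. Step 1 with $x=y$ gives
\begin{equation}\label{eq:defect}
|\la f_v-f_s,g_u-g_v\ra|\le4a_1[s,u],\qquad s\le v\le u .
\end{equation}
Let $G=[\alpha,\beta]$ be a block, of fixed index, in an adapted partition. Since
\[
\Lambda(s,u)=\Lambda(\alpha,u)-\Lambda(\alpha,s)-\la f_s-f_\alpha,g_u-g_s\ra,
\]
it suffices, by \eqref{eq:defect} and Lemma \ref{lem:lepingle}, to prove
\begin{equation}\label{eq:sew}
\E\max_{u\in G}|\Lambda(\alpha,u)|\lesssim\E\,a_1^\sharp(G).
\end{equation}

For each $l$, put $\tau^l_0=\alpha$. Let $\tau^l_{k+1}$ be the first $u\in(\tau_k^l,\beta]$ with $a_1^+[\tau^l_k,u]>2^l$, or $\beta$ if there is none. At most $2N_l(G)$ of these times lie in $(\alpha,\beta)$, where $N_l$ refers to $a_1$. For $t\in(\alpha,\beta]$, let $\rho_l(t)$ be the largest $\tau^l_k<t$. It is known at time $t-1$, and
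\begin{equation}\label{eq:pred}
\rho_l(t)=t-1\qquad\text{or}\qquad a_1[\rho_l(t),t]\le2^l .
\end{equation}
For large $l$ we have $\rho_l(t)=\alpha$. By \eqref{eq:defect} and \eqref{eq:pred}, $\la f_{t-1}-f_{\rho_l(t)},dg_t\ra\to0$ as $l\to-\infty$. Hence $\Lambda(\alpha,u)=\sum_lM^l_u$ for $u\in G$, with the martingales
\[
M^l_u=\sum_{\alpha<t\le u\wedge\beta}\la f_{\rho_l(t)}-f_{\rho_{l+1}(t)},dg_t\ra .
\]
Let $v<v'$ be consecutive times in the merged sequence of the $\tau^l_k$ and $\tau^{l+1}_k$. On $(v,v']$ the functions $\rho_l,\rho_{l+1}$ are constant; one equals $v$ and the other some $s\le v$. By \eqref{eq:defect} and \eqref{eq:pred},
\[
|M^l_u-M^l_v|=|\la f_v-f_s,g_u-g_v\ra|\le2^{l+3},\qquad v<u\le v' .
\]
This difference vanishes if $v=\alpha$, and there are at most $4N_l(G)$ other intervals. Davis' inequality along the merged sequence gives $\E\max_u|M^l_u|\lesssim2^l\,\E N_l(G)^{1/2}$. Summation over $l$ proves \eqref{eq:sew}.

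Now \eqref{eq:gauge} follows from \eqref{eq:Hsplit}. Finally $\Pi_u=\Lambda(0,u)+\la f_0,g_u-g_0\ra$, so Doob's inequality gives $\E\max_u|\Pi_u|\lesssim V(a_3)+1\lesssim1$. The same holds for $\Pi'$. \qed

\subsection{The Proof of Proposition \ref{prop:example}}
Here the balls are the cylinders, $Q_t(x)$ is the cylinder of length $t$ containing $x$, and $r_i$ denotes the $i$-th coordinate. Fix $M\ge1$. Put $\phi(t)=\operatorname{sign}(t)\min(1,(|t|-M)_+)$, and let $\eta$ be the standard Gaussian mean of $|\phi|$. Choose an integer $D\ge\eta^{-2}$ and large multiples $L_1,\dots,L_D$ of $D$ with $L_j\ge4\eta^{-2}L_{j+1}^2$. Then take $n\ge4L_1$.

A \emph{start of class $j$} is a number $s\in j+L_j\mathbb N_0$ with $s+L_j\le n$. Its class is determined by $s$ modulo $D$. It is \emph{current} at the times $t\in[s,s+L_j)$. Put
\[
\Phi_s=\phi\Big(L_j^{-1/2}\sum_{s<i\le s+L_j}r_i\Big).
\]
Then $\E_s\Phi_s=0$. By the central limit theorem, $\eta/2\le\E|\Phi_s|\le2\eta$ if $L_D$ is large. Let $\omega_j(t)=(D\eta)^{-1}\E_t|\Phi_s|$, where $s$ is the start of class $j$ current at $t$, and let $\omega_j(t)=0$ if there is none. Call a start $s$ of class $j$ \emph{active} if $\sum_{i<j}\omega_i(s)\le4$. This event depends on the first $s$ coordinates. It has probability at least $1/2$, because $\E\omega_i(s)\le2/D$. Define
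\[
K(x,y)=\frac1{D\eta^2}\sum_s2^s\,1_{\{Q_s(x)=Q_s(y)\}}\,1_{\{s\text{ active}\}}(x)\,\Phi_s(x)\Phi_s(y).
\]
This kernel is symmetric, $T1=0$ and $|K|\le2/d$. For two bumps on a cylinder $Q$ of length $t$, the term $s$ contributes at most $2^{s-t}\mu(Q)$ if $s<t$. By cancellation it contributes at most $4^{t-s}\mu(Q)$ if $s\ge t$. This gives \eqref{eq:WBP}.

Only active starts current at $t$ contribute to the triple integral for $Q$, and one of class $j$ contributes at most $4\omega_j(t)$. Let $j$ be the largest class that has such a start $s$. Since $\phi$ is $1$-Lipschitz and $t-s<L_j$, we have for $i<j$
\[
\omega_i(t)\le\omega_i(s)+\frac2D+\frac{2L_jL_i^{-1/2}}{D\eta}\le\omega_i(s)+\frac3D .
\]
The term $2/D$ accounts for a possible new start of class $i$ in $(s,t]$. Also $\omega_j(t)\le1$. So the averaged integral is at most $4(4+3+1)=32$.

Finally, let $f=n^{-1/2}\sum_{i\le n}r_i$, so that $\|f\|_2=1$. For a start of class $j$ we have $\E_s(\Phi_sf)\ge(L_j/n)^{1/2}M\eta/2$, and there are at least $n/(2L_j)$ such starts. Therefore
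\[
\la Tf,f\ra=\frac1{D\eta^2}\sum_s\E\Big[1_{\{s\text{ active}\}}\big(\E_s(\Phi_sf)\big)^2\Big]\ge\frac{M^2}{16}.
\]
Since $M$ was arbitrary, the proposition is proved. \qed

\paragraph{Closing Remark.}
The pointwise nature of \eqref{eq:H} enters through the bounds $h\le1$ and \eqref{eq:crude} in Theorem \ref{th:comb}, and Proposition \ref{prop:example} shows that it cannot be dispensed with. The doubling property enters through the comparability of close cubes and of parents and children. Our theorem therefore does not contain the non-doubling results of \cite{Hy,Ma,GH}, which assume smoother kernels. We have not tried to optimize the dependence of the constant on $E$.

\end{document}
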